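\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Limits of $p$-harmonic circle maps]
{Limits of $p$-harmonic circle maps with non-uniquely ergodic stretch lamination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
As $p\to\infty$, the $p$-harmonic maps from a closed hyperbolic surface to the circle accumulate on best Lipschitz maps, and their normalized conjugates accumulate on transverse measures of a geodesic lamination. Daskalopoulos and Uhlenbeck conjectured that the limiting map, the limiting measure and its cohomology class are all unique. We show that the last two statements fail in every genus. The examples come from a sequence of curves with rapidly growing twisting, and their limit sets contain an interval of measures on a minimal filling lamination. We also prove the first statement: the maps themselves always converge.
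\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the limit, as $p\to\infty$, of $p$-harmonic maps from a closed oriented hyperbolic surface $X$ to the circle. Fix a non-trivial homotopy class of maps $X\to\RR/\ZZ$. Let $u_p$ minimize $\int_X|du|^p$ in this class, and set
\[
E_p=\int_X|du_p|^p
\qquad\text{and}\qquad
V_p=\frac{|du_p|^{p-2}\,{*du_p}}{E_p}.
\]
The form $V_p$ is closed, and its primitive is a $q$-harmonic function with $1/p+1/q=1$. Daskalopoulos and Uhlenbeck \cite{DU} proved that, along a subsequence, $u_p$ tends to a best Lipschitz map $u$, which they call \emph{$\infty$-harmonic}, and $V_p$ tends weakly to the derivative of a function $v$ of least gradient. The set where $u$ stretches most is a geodesic lamination, and $dv$ is a transverse measure on it. They conjecture \cite[\S9]{DU} that the choice of subsequence is irrelevant:
\begin{enumerate}
\item[(U1)] the map $u$ is unique up to a rotation of the circle;
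\item[(U2)] the measure $dv$ is unique;
\item[(U3)] the cohomology class of $dv$ is unique.
\end{enumerate}
We settle all three statements.

Our counterexample to (U2) and (U3) uses an idea of Leininger, Lenzhen and Rafi \cite{LLR}. They consider curves $\gamma_k$ such that consecutive curves are disjoint and $\gamma_{k+2}$ twists a large number $r_k$ of times around $\gamma_k$. When the $r_k$ grow quickly, the even and the odd curves approach different ergodic measures on one lamination. A Teichm\"uller ray meets the curves one at a time, and so it oscillates between the two measures. We build such a sequence in genus two, and let $\log p$ play the part of time.

\begin{theorem}\label{Thm:diverge}
There are a closed hyperbolic surface $X$ of genus two, a homotopy class of maps $X\to\RR/\ZZ$, and a minimal filling lamination $\lambda$ with exactly two ergodic measures $\nu_0,\nu_1$ of unit length, such that for some sequence $p_k\to\infty$,
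\[
V_{p_{2k}}\to\tfrac23\nu_0+\tfrac13\nu_1
\qquad\text{and}\qquad
V_{p_{2k+1}}\to\tfrac13\nu_0+\tfrac23\nu_1 .
\]
Every measure on the segment between these two limits is an accumulation point of $V_p$, and no two of these measures are cohomologous. Statements \textup{(U2)} and \textup{(U3)} also fail in every higher genus.
\end{theorem}

The coefficients have a simple origin. The energy of $u_p$ lives within distance about $p^{-1/2}$ of $\lambda$, and at this resolution a leaf can be followed only for length about $\log p$. When $\log p$ is close to the length of $\gamma_{k+2}$, the lamination looks like the closed leaves $\gamma_k$ and $\gamma_{k+1}$ together with three spiraling leaves. Four of the six ends spiral onto $\gamma_k$ and two onto $\gamma_{k+1}$. The six ends turn out to carry equal shares of $V_p$.

One might expect the maps $u_p$ to oscillate as well. They never do.

\begin{theorem}\label{Thm:converge}
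Let $X$ be any closed oriented hyperbolic surface. In every homotopy class of maps $X\to\RR/\ZZ$, the $p$-harmonic maps, normalized at a base point, converge uniformly as $p\to\infty$. The same holds for equivariant functions in any real cohomology class. In particular, \textup{(U1)} is true.
\end{theorem}

\subsection*{History and related results}
For the Dirichlet problem in a Euclidean domain, limits of $p$-harmonic functions were studied by Bhattacharya, DiBenedetto and Manfredi \cite{BDM}. Convergence follows from Jensen's comparison principle \cite{Jensen}, which Peres, Schramm, Sheffield and Wilson extended to length spaces \cite{PSSW}. That principle fails for circle-valued maps. In Fermi coordinates $(t,\rho)$ on a hyperbolic collar, both $t$ and $t+\log\cosh\rho$ solve the $\infty$-Laplace equation, and their difference is constant on the boundary. Theorem~\ref{Thm:converge} uses an additional property of limits of $p$-harmonic maps (Lemma~\ref{Lem:level}), and makes no claim about arbitrary viscosity solutions.

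The link between best Lipschitz maps and laminations goes back to Thurston \cite{Thurston}; see also Gu\'eritaud and Kassel \cite{GK}. The analytic approach is that of \cite{DU}, and Backus \cite{Backus} has extended it to differential forms. These results give limits along subsequences, and they imply (U2) when the lamination carries only one measure up to scale. To our knowledge the three conjectures were otherwise open.

Besides \cite{LLR}, our construction relies on two earlier ones. The interval exchange which carries our curves is of the type introduced by Keane \cite{Keane77}. We turn it into a hyperbolic surface by the method of Farre, Landesberg and Minsky \cite{FLM}, which rests on a theorem of Calderon and Farre \cite{CF}. Non-unique ergodicity only makes room for several limits. The new step is to determine which measure the equation selects at a given $p$.

The idea of \cite{LLR} has been carried over to Weil--Petersson rays in \cite{BLMR}. Oscillation between scales also prevents convergence in other selection problems, such as the zero-temperature limit of Chazottes and Hochman \cite{CH} and the vanishing-viscosity limit of Liu, Tran and Yu \cite{LTY}. In those examples the oscillation is built into a potential of limited regularity. Here the only data are a hyperbolic metric and an integral class.

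\subsection{Notation}
Integrals over a surface are taken with respect to hyperbolic area unless a measure is shown. The letter $C$ denotes a positive constant which may change from line to line. It may depend on $X$, but not on $k$ or $p$, and the same convention applies to $O(\cdot)$. Intervals that are exchanged are closed on the left and open on the right, and $|I|$ is the length of $I$.

\section{Background}

\subsection{$p$-harmonic maps}
Let $0\neq c\in H^1(X;\RR)$ and fix $o\in\HH$. A \emph{map in the class $c$} is a function $u$ on $\HH$ with $u(gx)=u(x)+c(g)$ for all $g\in\pi_1(X)$. For integral $c$, these are the lifts of the circle maps in one homotopy class. The difference of two such maps is a function on $X$.

For $p>2$ there is a unique minimizer $u_p$ of $\int_X|du|^p$ with $u_p(o)=0$. It is $C^{1,\alpha}$ \cite{Tolksdorf}, and by uniqueness it varies continuously with $p$ in the $C^1$ topology. Every sequence $p\to\infty$ has a subsequence along which $u_p$ converges uniformly to a Lipschitz map, and $E_p^{1/p}$ tends to the least Lipschitz constant in the class \cite{DU}. We call these limits \emph{$\infty$-harmonic}.

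The vector field $\Xi_p=|du_p|^{p-2}\nabla u_p/E_p$ is divergence free, and $\int_X\zeta\wedge V_p=\int_X\zeta(\Xi_p)$ for every $1$-form $\zeta$. By H\"older's inequality,
\begin{equation}\label{Eq:mass}
\int_X|\Xi_p|\leq\big(\area(X)/E_p\big)^{1/p}.
\end{equation}

\subsection{Foliations and laminations}\label{Sec:foliations}
Suppose the horizontal foliation of a translation surface has no saddle connection. Then it is minimal \cite{Keane75}. Straightening its leaves gives a minimal filling oriented geodesic lamination, with one complementary ideal $n$-gon for each $n$-pronged singularity and with the same transverse measures \cite{Levitt}. A transverse measure is determined by its homology class, and the number of ergodic measures, up to scale, is at most the genus \cite{Katok}.

We identify transverse measures on an oriented lamination with closed currents. Equivalently, they are the divergence-free vector measures which are supported on the lamination and positively tangent to it \cite{Sullivan}. The mass of the current is the length of the measured lamination.

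\subsection{Orthogeodesic foliation}\label{Sec:ortho}
Let $\lambda$ be a minimal filling lamination on a hyperbolic surface. The fibers of the nearest-point projection to $\lambda$ fit together into a singular foliation, and arc length along $\lambda$ gives it a transverse measure. This is the \emph{orthogeodesic foliation}. Its intersection number with a transverse measure on $\lambda$ is the length of that measure. We use the following case of a theorem of Calderon and Farre.

\begin{theorem}[\cite{CF}]\label{Thm:CF}
Let $\lambda$ be a minimal filling lamination and $\kappa$ an essential simple closed curve on a closed oriented surface of genus at least two. There is a hyperbolic structure $X$ in which the orthogeodesic foliation of $\lambda$ is measure equivalent to $\kappa$ with weight one.
\end{theorem}

The non-singular leaves then fill a cylinder of height one. As in \cite{FLM}, collapsing the leaves gives a $1$-Lipschitz map $f\colon X\to\RR/\ZZ$ in the class $c$ dual to $\kappa$. Near almost every point, $f$ is the arc length parameter of the nearest point of $\lambda$, so
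\begin{equation}\label{Eq:df}
|df|(x)=\frac1{\cosh d(x,\lambda)}\qquad\text{almost everywhere.}
\end{equation}
Suppose that $\lambda$ is oriented and always crosses $\kappa$ positively. Then a transverse measure $\nu$ has length $i(\nu,\kappa)=c([\nu])$. Hence $f$ increases at unit speed along every leaf, and the least Lipschitz constant in the class $c$ is $1$.

\subsection{Fermi coordinates}\label{Sec:Fermi}
Let $t$ be arc length along a geodesic $l\subset\HH$, and let $\rho$ be the signed distance to $l$. The area element is $\cosh\rho\,dt\,d\rho$, and distances satisfy
\begin{equation}\label{Eq:Fermi}
\cosh d=\cosh\rho_1\cosh\rho_2\cosh(t_1-t_2)-\sinh\rho_1\sinh\rho_2 .
\end{equation}
Along any unit speed geodesic, $\sinh\rho(s)$ is a linear combination of $e^s$ and $e^{-s}$. This has two consequences.
\begin{enumerate}
\item[(F1)] If both ends of a geodesic segment are at bounded distance from $l$, then a point of the segment at distance at least $s$ from both ends is within $O(e^{-s})$ of $l$.
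\item[(F2)] If a complete geodesic does not cross $l$, then $\sinh|\rho(s)|\leq e^{|s|}\sinh|\rho(0)|$ along it.
\end{enumerate}

\section{Minimal lamination}

\subsection{Construction of curves}
A \emph{standard exchange} is a piecewise translation of the disjoint union of two intervals $I$ and $J$. It has five pieces $A,B,P,Q,R$, with $|Q|=|R|$. From left to right, the pieces and their images are arranged as follows:
\[
\begin{array}{r|c|c}
 & I & J\\ \hline
\text{pieces} & A\ \ P\ \ Q & B\ \ R\\
\text{images} & R\ \ P\ \ A & Q\ \ B
\end{array}
\]

\begin{lemma}\label{Lem:induce}
Suppose that, for an integer $r\geq1$ and positive numbers $|A'|$, $|B'|$, $|P'|$, $|Q'|$, a standard exchange satisfies
\begin{equation}\label{Eq:widths}
\begin{aligned}
|A|&=r(|P|+|Q|)+|P'|, &\qquad |B|&=|A'|,\\
|P|&=|B'|+|Q'|, & |Q|&=|P'|+|Q'|.
\end{aligned}
\end{equation}
Then its first return map to the union of $I'=J$ and $J'=P$ is a standard exchange whose pieces have these lengths. The itineraries of the pieces, up to their return, are
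\begin{equation}\label{Eq:words}
A'=B,\quad B'=PA^r,\quad P'=RA^{r+1}Q,\quad Q'=RA^r,\quad R'=PA^rQ.
\end{equation}
\end{lemma}

\begin{proof}
Put $w=|P|+|Q|$ and $s=|Q'|$, and write $I=[0,|A|+w)$. The exchange translates $A$ by $w$, and $|A|=rw+|Q|-s$.

The image of $P$ is $[|Q|,w)$. After $r$ passes through $A$ it occupies $|A|+[s,|P|+s)$. Its first part, of length $|P|-s$, is then the right end of $P$, which gives $B'$. Its last part is the left end of $Q$ and goes next to the left end of $J$, which gives $R'$.

The image of $R$ is $[0,|Q|)$. After $r+1$ passes, $[0,|Q|-s)$ becomes the right end of $Q$, which gives $P'$. After $r$ passes, $[|Q|-s,|Q|)$ becomes the left end of $P$, which gives $Q'$. Finally, $B$ returns at once to the right end of $J$. The pieces and their images are in the required order.
\end{proof}

Given positive integers $r_k$, we define words in the five letters. The words $A_0,\dots,R_0$ are the letters themselves, and level $k+1$ is obtained from level $k$ by \eqref{Eq:words} with $r=r_k$. Let $h(\cdot)$ denote the length of a word, and let $H_k$ be the greatest length of a word of level $k$. Since $H_k$ depends only on $r_0,\dots,r_{k-1}$, we may fix a sequence with
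\begin{equation}\label{Eq:growth}
r_k\geq(2H_k)^3\qquad\text{for all }k\geq0.
\end{equation}
Note that $H_{k+1}\geq r_kh(A_k)$. In particular, $\sum H_k/r_k<\infty$.

Solving \eqref{Eq:widths} for the old lengths in terms of the new ones gives a non-negative $4\times4$ matrix. Its zero pattern is primitive and does not depend on $r$. By compactness there are non-zero, non-negative length vectors at all levels which satisfy \eqref{Eq:widths} with $r=r_k$, and by primitivity they are positive. Let $T$ be the standard exchange of level $0$. By Lemma~\ref{Lem:induce} it induces a standard exchange at every level. We use the same symbol for a piece of level $k$ and for its itinerary. The $T$-images of a piece before its return form its \emph{tower}, and the five towers of each level partition the domain of $T$.

Place $I_0$ and $J_0$ end to end and close them up into a circle $\kappa$. Then $T$ rotates the arc $Q_0\cup B_0\cup R_0$ rigidly, and it reverses the cyclic order of the three arcs
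\begin{equation}\label{Eq:arcs}
A_0,\qquad P_0,\qquad Q_0\cup B_0\cup R_0 .
\end{equation}
Form the translation surface
\[
S=\big([-\tfrac12,\tfrac12]\times\kappa\big)\big/\,(\tfrac12,y)\sim(-\tfrac12,Ty).
\]
It has genus two and one cone point, of angle $6\pi$. The arcs \eqref{Eq:arcs} give its three vertical saddle connections. We identify $\kappa$ with $\{0\}\times\kappa$, so that $T$ is the return map of the horizontal flow.

Let $\gamma_k$ be the closed curve which runs once through the tower $A_k$ and closes up along $I_k$. We have
\begin{equation}\label{Eq:twist}
A_{k+1}=B_k\qquad\text{and}\qquad A_{k+2}=P_kA_k^{r_k}.
\end{equation}
Thus $\gamma_{k+1}$ is disjoint from $\gamma_k$, and $\gamma_{k+2}$ twists $r_k$ times around $\gamma_k$, as in \cite{LLR}.

\subsection{Saddle connections}

\begin{lemma}\label{Lem:minimal}
The horizontal foliation of $S$ has no saddle connection.
\end{lemma}

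\begin{proof}
Let $\Sigma$ consist of the left endpoints of $A_0$, $P_0$ and $Q_0$. We must show that no positive iterate of $T$ takes a point of $\Sigma$ into $\Sigma$. A point of $\Sigma$ can lie only on the left edge of a tower. At each level, the five left edges join up into three disjoint orbit segments:
\[
R\text{ followed by }A,\qquad P,\qquad Q\text{ followed by }B.
\]
By the proof of Lemma~\ref{Lem:induce}, these lie respectively in the left edge of $P'$, in that of $B'$, and in that of $R'$ followed by $A'$. So distinct segments lie in distinct segments of the next level. By induction, each segment contains exactly one point of $\Sigma$.

At level $k$, the point which follows any of the three segments is interior to $A_k$ or to $B_k$, because $|A_k|>|P_k|+|Q_k|$ and $|B_k|>|Q_k|$. Hence the forward orbit of a point of $\Sigma$ avoids $\Sigma$ for at least $\min\{h(A_k),h(B_k)\}$ steps. This number tends to infinity.
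\end{proof}

Let $\lambda$ be the corresponding oriented lamination. It is minimal and filling, and its complement is one ideal hexagon. Until the end of Section~\ref{Sec:limit}, $X$, $c$ and $f$ are those given by Section~\ref{Sec:ortho} for this $\lambda$ and $\kappa$. We lift $f$ to $\HH$ and add a constant so that $f(o)=0$.

\section{Non-unique ergodicity}

We base loops on the arc obtained from $\kappa$ by removing the left endpoint of $I_0$. Flowing for unit time from the interior of a piece of level $0$ defines an element of $\pi_1(S)$. Taking products, each word $W$ defines an element $g_W$ with $c(g_W)=h(W)$. Write $[W]$ for its homology class. A $T$-invariant probability measure $\nu$ corresponds to a transverse measure on $\lambda$ of unit length. Its class is $\sum\nu(x)[x]$, where $x$ runs over the five letters.

\begin{proposition}\label{Prop:NUE}
The lamination $\lambda$ has exactly two ergodic measures $\nu_0,\nu_1$ of unit length, and
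\[
\frac{[A_{2k}]}{h(A_{2k})}\to[\nu_0]
\qquad\text{and}\qquad
\frac{[A_{2k+1}]}{h(A_{2k+1})}\to[\nu_1].
\]
\end{proposition}

\begin{proof}
By \eqref{Eq:twist}, the normalized classes of $A_k$ and $A_{k+2}$ differ by $O(H_k/r_k)$, so both sequences converge. Let $\theta_k$ be the uniform probability measure on an orbit segment which runs once through the tower $A_k$. By Lemma~\ref{Lem:minimal}, return times to short intervals are long. Hence every weak limit of the $\theta_k$ is non-atomic and $T$-invariant. Since an invariant measure is determined by its class, $\theta_{2k}$ and $\theta_{2k+1}$ converge to measures $\nu_0$ and $\nu_1$.

If $j\geq k$ have the same parity, then \eqref{Eq:twist} shows that $\theta_j$ gives the tower $A_k$ mass at least $1-\sum_{i\geq k}H_i/r_i$. So the $\nu_0$-mass of the tower $A_{2k}$ and the $\nu_1$-mass of the tower $A_{2k+1}=B_{2k}$ both tend to $1$. These towers are disjoint, and therefore $\nu_0$ and $\nu_1$ are mutually singular. In genus two there are at most two ergodic measures, so they must be $\nu_0$ and $\nu_1$.
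\end{proof}

\section{Closed geodesics near the lamination}\label{Sec:geodesics}

Fix a large $k$, and drop the index from $A_k,\dots,R_k$, $r_k$ and $H_k$. Set
\[
L=r\,h(A),\qquad s=\lceil L/h(B)\rceil,\qquad W=A^r\,P\,A^r\,Q\,B^s\,R .
\]
We regard $W$ as a cyclic word, and call the displayed $P$, $Q$ and $R$ its \emph{connectors}. By \eqref{Eq:growth},
\begin{equation}\label{Eq:sizes}
H\leq L^{1/3},\qquad s\leq r_{k+1},\qquad n:=h(W)=3L+O(H).
\end{equation}
Let $\Gamma=\Gamma_k$ be the closed geodesic representing $g_W$, and let $\ell$ be its length. We will show that $f$ increases along $\Gamma$ at almost unit speed, and that $\Gamma$ rarely comes very close to itself.

\subsection{Subwords}
A word is \emph{legal} if it occurs in the itinerary of a non-singular horizontal leaf. Put $K=\lfloor L/2-2\log L\rfloor$. The \emph{window} at a position $i\in\ZZ/n\ZZ$ is the subword of $W$ of length $2K+1$ centered at $i$.

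\begin{lemma}\label{Lem:subwords}
Every subword of $W$ of length $L$ is legal. The number of pairs of distinct positions with equal windows is $o(L)$.
\end{lemma}

\begin{proof}
By \eqref{Eq:widths}, $|A|>r(|P|+|Q|)$ and $|B|>r_{k+1}|Q|$. So in the level $k$ itinerary of a leaf, each maximal run of $A$'s has at least $r$ terms, and each maximal run of $B$'s has at least $s$ terms. Moreover, such runs separate consecutive occurrences of $P$, $Q$ and $R$. Hence $A^rPA^r$, $A^rQB^s$ and $B^sRA^r$ are legal. A subword of $W$ of length $L$ meets at most one connector, so it lies in one of these three words.

For the second statement, note that the substitution \eqref{Eq:words} is invertible after abelianization: one recovers in turn $B=A'$, $Q=R'-B'$, $A=P'-Q'-Q$, and then $P$ and $R$. So the five words of level $k$ have linearly independent vectors of letter counts. We draw two conclusions.

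First, no word of length $2H$ occurs both in a power of $A$ and in a power of $B$. By the theorem of Fine and Wilf \cite{FW}, such a word would have period $\gcd(h(A),h(B))$, and the letter counts of $A$ and $B$ would be proportional. Second, $APA$ does not have period $h(A)$. Otherwise $AP=PA$, and $A$ and $P$ would be powers of one word.

Call a position \emph{good} if its window contains a connector together with at least $2H$ letters on each side. By the first conclusion, the two ends of a good window determine which connector it contains. The window begins periodically, with period $h(A)$ or $h(B)$. By the two conclusions, this period is first broken inside the window, at a place which is fixed relative to the connector. Thus distinct good positions have distinct windows.

The number $N$ of other positions is $O(H+\log L)$, and each of them shares its window with at most one good position. So there are at most $N^2+N=O(L^{2/3})$ pairs.
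\end{proof}

\subsection{Length}
A bi-infinite word $(x_j)$ defines elements $g_j\in\pi_1(X)$ by $g_0=1$ and $g_j=g_{j-1}g_{x_j}$. Since $f(g_jo)=j$, we have
\[
|i-j|\leq d(g_io,g_jo)\leq C|i-j|.
\]
So the sequence $(g_jo)$ is at Hausdorff distance at most $C$ from a geodesic. For the itinerary of a horizontal leaf, this geodesic is a leaf of the lifted lamination $\tilde\lambda$. We always parametrize leaves of $\tilde\lambda$ by the value of $f$, which is an arc length parameter.

From now on $(x_j)$ is the periodic word defined by $W$, and $\tilde\Gamma$ is its geodesic. By Lemma~\ref{Lem:subwords}, for each $i$ there is a leaf $l_i$ of $\tilde\lambda$ with
\begin{equation}\label{Eq:shadow}
d(l_i(j),g_jo)\leq C\qquad\text{for }|j-i|\leq L/2.
\end{equation}
By (F1), it follows that
\begin{equation}\label{Eq:close}
d(y,l_i)\leq Ce^{-L/2}\qquad\text{for $y\in\tilde\Gamma$ at bounded distance from $g_io$,}
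\end{equation}
and that $\tilde\Gamma$ and $l_i$ run in the same direction there.

\begin{lemma}\label{Lem:length}
We have $1-Ce^{-L}\leq n/\ell\leq1$.
\end{lemma}

\begin{proof}
The upper bound holds because $f$ is $1$-Lipschitz. Let $y$ have Fermi coordinates $(t,\rho)$ with respect to a leaf $l$. Compare $f(y)$ with $f(l(t\pm\tau))=t\pm\tau$ and let $\tau\to\infty$. By \eqref{Eq:Fermi},
\[
|f(y)-t|\leq\log\cosh\rho\leq\rho^2/2 .
\]
Cut one period of $\tilde\Gamma$ into segments with lengths between $1$ and $2$. By \eqref{Eq:close}, each segment is within $Ce^{-L/2}$ of a leaf. By \eqref{Eq:Fermi}, its length exceeds the length of its projection to that leaf by at most $Ce^{-L}$. So its length exceeds the increase of $f$ along it by at most $Ce^{-L}$. Summing gives $\ell-n\leq C\ell e^{-L}$.
\end{proof}

\subsection{Overlaps}
Put $\rho_0=Le^{-L/2}$, and let $Y$ be the $\rho_0$-neighborhood of the core geodesic in $\HH/\langle g_W\rangle$. The covering map restricts to a local isometry $\iota\colon Y\to X$. For $y\in Y$, let $m(y)$ be the number of points in $\iota^{-1}(\iota(y))$.

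\begin{lemma}\label{Lem:overlap}
Let $\beta$ be a probability measure on $Y$ which is invariant under translation along the core. Then $\int(m-1)\,d\beta\to0$ as $k\to\infty$, uniformly in $\beta$.
\end{lemma}

\begin{proof}
We first explain how to read a word from the geometry. The lifts of $\kappa$ to the universal cover of $S$ are the edges of a dual tree. Let $\tilde\kappa$ be the base lift. The edges $g_j\tilde\kappa$ form a geodesic in this tree. The region between two consecutive ones is a thickened planar tree of vertical saddle connections, all of whose vertices have valence six. The two lifts face each other along exactly one saddle connection. So the pair of lifts determines which arc of \eqref{Eq:arcs} contains the letter $x_j$. In an itinerary, each maximal run of letters from the third arc has the form $Q_0B_0\cdots B_0R_0$. Hence $x_j$ is determined by the arcs of $x_{j-1}$, $x_j$ and $x_{j+1}$.

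Lift $y\in Y$ to a point near $\tilde\Gamma$, and choose $i$ with $d(y,g_io)\leq C$. Then $m(y)$ is the number of cosets $g\langle g_W\rangle$ with $d(y,g\tilde\Gamma)\leq\rho_0$. For such a $g$, set $i'=i-c(g)$. Then $f(gg_{i'}o)=i$, and so $d(y,gg_{i'}o)\leq C$. By \eqref{Eq:close}, the leaves $l_i$ and $gl_{i'}$ both pass within $C\rho_0$ of $y$. They do not cross, so (F2) and \eqref{Eq:shadow} give
\[
d(g_{i+j}o,\;gg_{i'+j}o)\leq C\qquad\text{for }|j|\leq L/2-\log L .
\]
The corresponding two geodesic segments in the tree have endpoints a bounded distance apart, so they coincide away from their ends. Since $c(\kappa)=0$, edges which coincide have the same index $j$. For large $k$ we obtain
\[
g_{i+j}\tilde\kappa=gg_{i'+j}\tilde\kappa\qquad\text{for }|j|\leq K+2 .
\]
Thus the windows at $i$ and $i'$ are equal. Only the identity preserves two distinct lifts of $\kappa$, so the residue of $i'$ modulo $n$ determines the coset of $g$.

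It follows that $m(y)-1$ is at most the number of other positions with the same window as $i$. The points $y$ assigned to one position have $\beta$-measure at most $C/\ell$. Since $\ell\geq n\geq3L$, the result follows from Lemma~\ref{Lem:subwords}.
\end{proof}

\section{Limit set of the measures}\label{Sec:limit}

We begin with two estimates which hold for all large $p$. Put
\[
\sigma_p=\int_{-\infty}^\infty\cosh^{1-p}\rho\,d\rho=(1+o(1))\sqrt{2\pi/p}.
\]

\begin{lemma}\label{Lem:support}
Every accumulation point of $V_p$ as $p\to\infty$ is a transverse measure of unit length on $\lambda$.
\end{lemma}

\begin{proof}
We have $E_p^{1/p}\to1$, so $\int_X|\Xi_p|\leq1+o(1)$ by \eqref{Eq:mass}. Since $\Xi_p$ is divergence free,
\[
\int_Xdf(\Xi_p)=\int_Xdu_p(\Xi_p)=1 .
\]
By \eqref{Eq:df}, the measures $|\Xi_p|$ concentrate on $\lambda$ with mass tending to one, and the angle between $\Xi_p$ and $\nabla f$ tends to zero in these measures. Near $\lambda$, the vector $\nabla f$ is close to the unit tangent of the nearby leaves. So any limit is divergence free, has mass one, and is positively tangent to $\lambda$.
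\end{proof}

\begin{lemma}\label{Lem:upper}
For large $p$ we have $E_p\leq3\sigma_p(\log p+C)$.
\end{lemma}

\begin{proof}
Use $f$ as a competitor. The lamination has zero area, and we divide the complementary hexagon into six regions according to the nearest side. Each end of a side is asymptotic to another side. So, in Fermi coordinates along a side, its region lies in $\{0\leq\rho\leq Ce^{-|t|}\}$. By \eqref{Eq:df},
\[
E_p\leq\int_X|df|^p\leq6\int_{-\infty}^\infty\min\{\sigma_p/2,\;Ce^{-|t|}\}\,dt .
\]
Splitting the last integral at $|t|=\frac12\log p$ gives the claim.
\end{proof}

For a suitable $p$, the annulus $Y$ already accounts for all of this energy. That determines $V_p$.

\begin{proposition}\label{Prop:select}
Let $p_k=e^L/L$, where $L=r_kh(A_k)$. For every continuous $1$-form $\zeta$ on $X$,
\[
\int_X\zeta\wedge V_{p_k}-\frac1\ell\int_{\Gamma_k}\zeta\longrightarrow0 .
\]
\end{proposition}

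\begin{proof}
Write $p=p_k$ and $u=u_p$, and pull $du$ back to $Y$. Let $\tau$ be the unit vector field on $Y$ which points forward along the curves $\rho=\text{const}$. Define
\[
Z=\int_Y\cosh^{-p}\rho=\ell\int_{-\rho_0}^{\rho_0}\cosh^{1-p}\rho\,d\rho,
\]
and let $\beta$ be the probability measure on $Y$ with density $Z^{-1}\cosh^{-p}\rho$. Since $p\rho_0^2=L\to\infty$, Lemma~\ref{Lem:length} and \eqref{Eq:sizes} give $Z=(3+o(1))L\sigma_p$. Set
\[
\phi=|du|\cosh\rho\qquad\text{and}\qquad F=\phi^p/m .
\]
By Lemma~\ref{Lem:upper},
\begin{equation}\label{Eq:F}
\int F\,d\beta=\frac1Z\int_{\iota(Y)}|du|^p\leq\frac{E_p}Z\leq1+o(1).
\end{equation}

The integral of $du$ around each curve $\rho=\text{const}$ is $n$. Therefore
\begin{equation}\label{Eq:period}
\int\phi\,d\beta\geq\int du(\tau)\cosh\rho\,d\beta=\frac n\ell .
\end{equation}
Since $pe^{-L}\to0$, Jensen's inequality and Lemma~\ref{Lem:length} give
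\[
\int\phi^{p/2}\,d\beta\geq(n/\ell)^{p/2}\geq1-o(1).
\]
On the other hand, $(\sqrt m-1)^2\leq m-1$, so by Lemma~\ref{Lem:overlap},
\begin{equation}\label{Eq:CS}
0\leq\int\big(\phi^{p/2}-\sqrt F\big)\,d\beta
\leq\Big(\int F\,d\beta\Big)^{1/2}\Big(\int(m-1)\,d\beta\Big)^{1/2}=o(1).
\end{equation}
Hence $\int\sqrt F\,d\beta\geq1-o(1)$. Together with \eqref{Eq:F}, this yields
\[
\int\big(\sqrt F-1\big)^2\,d\beta\to0
\qquad\text{and}\qquad
E_p/Z\to1 .
\]
Since $\beta\{m>1\}\to0$, we see that $\phi^p\to1$ in $\beta$-measure, and so $|du|\to1$ in $\beta$-measure.

By \eqref{Eq:F} and \eqref{Eq:CS}, $\int\phi^{p/2}\,d\beta$ is bounded, and so $\int\phi\,d\beta\leq1+o(1)$. Comparing this with \eqref{Eq:period}, we get $\int(|du|-du(\tau))\,d\beta\to0$. Thus $\nabla u-\tau\to0$ in $\beta$-measure.

We can therefore choose $G\subset Y$ with $\beta(G)\to1$ such that $m=1$ on $G$, and such that $\phi^p\to1$ and $\nabla u-\tau\to0$ uniformly on $G$. The map $\iota$ is injective on $G$, and there
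\[
\Xi_p=\frac{\phi^p\cosh^{-p}\rho}{E_p}\,\frac{\nabla u}{|du|^2}
=\frac{\cosh^{-p}\rho}{Z}\,\big(\tau+o(1)\big).
\]
In particular $\int_{\iota(G)}|\Xi_p|\to1$. By \eqref{Eq:mass}, the mass of $\Xi_p$ on the rest of $X$ tends to zero. Hence
\[
\int_X\zeta(\Xi_p)=\int\zeta(\tau)\,d\beta+o(1)=\frac1\ell\int_\Gamma\zeta+o(1),
\]
where the last step uses $\rho_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:diverge}]
From the definition of $W$,
\[
[\Gamma_k]=2L\,\frac{[A_k]}{h(A_k)}+L\,\frac{[A_{k+1}]}{h(A_{k+1})}+O(H).
\]
We have $\ell=(3+o(1))L$. By Proposition~\ref{Prop:NUE}, the class $[\Gamma_k]/\ell$ tends to $\frac23[\nu_0]+\frac13[\nu_1]$ for even $k$, and to $\frac13[\nu_0]+\frac23[\nu_1]$ for odd $k$. By Proposition~\ref{Prop:select}, the same holds for the class of the current $V_{p_k}$. A measure on $\lambda$ is determined by its class, so Lemma~\ref{Lem:support} gives the two stated limits.

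The path $p\mapsto V_p$ is continuous and has bounded mass, so its set of accumulation points is connected. That set lies in the segment from $\nu_0$ to $\nu_1$, and hence it contains the middle third. Distinct points of this segment have distinct classes.

Finally, $X$ has finite covers of every genus greater than two. The pullback of $u_p$ to a cover is $p$-harmonic, and its normalized conjugate form is the pullback of $V_p$ divided by the degree. Pullback is injective on real cohomology, so (U2) and (U3) fail on the cover as well.
\end{proof}

\section{Convergence of the maps}

Now let $X$ be any closed oriented hyperbolic surface, and let $c$ be any non-zero real class. For a Lipschitz map $v$ in this class, put
\[
\Lip_v(x)=\lim_{r\to0}\ \esssup_{B(x,r)}|dv| .
\]
This is an upper semicontinuous function on $X$. We need the following strengthening of the usual absolute minimizing property.

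\begin{lemma}\label{Lem:level}
Let $u$ be $\infty$-harmonic, and let $v$ be a Lipschitz map in the same class. On every non-empty level set of $u-v$, the maximum of $\Lip_u$ is at most the maximum of $\Lip_v$.
\end{lemma}

\begin{proof}
Let $u_p\to u$ along a sequence. Fix a level $t$ and $\eta>0$, and let $\chi\colon\RR\to[t-\eta,t+\eta]$ be the nearest-point map. The competitor $u_p-\chi(u_p-v)$ has derivative $dv$ on $\Omega_p=\{|u_p-v-t|<\eta\}$, and derivative $du_p$ almost everywhere else. By minimality,
\[
\|du_p\|_{L^p(\Omega_p)}\leq\|dv\|_{L^p(\Omega_p)}.
\]
For large $p$, the set $\Omega_p$ contains $U=\{|u-v-t|<\eta/2\}$ and lies in $U'=\{|u-v-t|\leq2\eta\}$. Apply weak lower semicontinuity in $L^j(U)$ and H\"older's inequality, and then let $j\to\infty$. We obtain $\esssup_U|du|\leq\max_{U'}\Lip_v$. Now let $\eta\to0$ and use upper semicontinuity.
\end{proof}

The next lemma is the comparison with cones of Crandall, Evans and Gariepy \cite{CEG}, in a familiar form. We include the proof for our setting.

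\begin{lemma}\label{Lem:curves}
Let $u$ be $\infty$-harmonic, and suppose $a=\Lip_u(x)>0$. There is a $1$-Lipschitz path $\xi\colon[0,\infty)\to\HH$ starting at $x$ with $(u\circ\xi)'\geq a$ almost everywhere. There is another with $(u\circ\xi)'\leq-a$.
\end{lemma}

\begin{proof}
Fix $r$ smaller than the injectivity radius, and put $b(y)=\big(\max_{\overline B(y,r)}u-u(y)\big)/r$. Let $\psi$ be the positive part of $u-u(y)-b(y)d(y,\cdot)$ on $B(y,r)$, extended by zero to $X$. Lemma~\ref{Lem:level} with $v=u-\psi$ shows that $\Lip_u\leq b(y)$ on $\{\psi>0\}$. So along each radius from $y$, the function $\psi$ does not increase where it is positive. Since $\psi(y)=0$, it vanishes identically. That is,
\begin{equation}\label{Eq:cone}
u(z)\leq u(y)+b(y)\,d(y,z)\qquad\text{for }d(y,z)\leq r .
\end{equation}
Since $b$ is continuous, this gives $\Lip_u\leq b$.

Suppose $b(y)>0$, and let $y'$ maximize $u$ on $\overline B(y,r)$. Then \eqref{Eq:cone} shows that $d(y,y')=r$, and that $u(y')-u(z)\geq b(y)d(z,y')$ for $z\in[y,y']$. Hence $\Lip_u(y')\geq b(y)\geq\Lip_u(y)$. Iterating from $x$ gives a broken geodesic with steps of length $r$, on each of which $u$ increases by at least $ar$. A subsequential limit as $r\to0$ is the first path. For the second, replace $u$ by $-u$.
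\end{proof}

Suppose that $u$ and $\hat u$ are $\infty$-harmonic in the class $c$, and that $w=u-\hat u$ is not constant. For $t$ in the open interval $\mathcal I=(\min w,\max w)$, let $X_t=w^{-1}(t)\subset X$. Two applications of Lemma~\ref{Lem:level} give
\[
M(t):=\max_{X_t}\Lip_u=\max_{X_t}\Lip_{\hat u}.
\]
The function $M$ is upper semicontinuous. In what follows, a local maximum need not be strict.

\begin{lemma}\label{Lem:maxima}
The function $M$ has only finitely many points of local maximum in $\mathcal I$.
\end{lemma}

\begin{proof}
A family of pairwise disjoint geodesic laminations on $X$ is finite. So it is enough to show that $X_t$ contains a lamination whenever $M$ has a local maximum at $t$. The argument is a local version of the construction of the stretch lamination in \cite{Thurston,GK}.

Put $a=M(t)$, and choose $r>0$ so that $\Lip_u\leq a$ and $\Lip_{\hat u}\leq a$ on the $3r$-neighborhood of $X_t$. We have $a>0$, since otherwise $X_t$ would be open and closed. Let $\bar u=(u+\hat u)/2$. We claim that $\bar u$ increases by $ar$ along some geodesic segment of length $r$ which starts in $X_t$.

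Suppose not. By compactness there are $a_0<a$ and an open neighborhood $U$ of $X_t$, contained in its $r$-neighborhood, such that $\bar u(y)-\bar u(x)\leq a_0r$ whenever $x$ lies over $U$ and $d(x,y)=r$. For positive $a'\in(a_0,a)$, define a Lipschitz map in the class $c$ by
\[
v(x)=\min\Big\{\bar u(x)+(a-a')r,\ \max_{d(x,y)\leq r}\big(\bar u(y)-a'd(x,y)\big)\Big\}.
\]
Then $0\leq v-\bar u\leq(a-a')r$ everywhere. Over $U$, the map $v$ equals the second entry, and that maximum is attained only at points with $d(x,y)<r$. Hence $\Lip_v\leq a'$ on $U$.

Choose $x_0\in X_t$ with $\Lip_u(x_0)=a$. Since $u-\bar u=w/2$, the level set of $u-v$ through $x_0$ lies in $\{|w-t|\leq2(a-a')r\}$. For $a'$ close to $a$, this set lies in $U$. Lemma~\ref{Lem:level} then gives $a\leq a'$, a contradiction which proves the claim.

Along the segment given by the claim, both $u$ and $\hat u$ increase at rate $a$, so the segment lies in $X_t$. At its terminal point $y$ we have $\Lip_u(y)=a$. Let $\xi$ be an ascending path from $y$, as in Lemma~\ref{Lem:curves}. For $s\leq r$, let $z$ be the point of the segment at distance $s$ from $y$. Then $u(\xi(s))-u(z)\geq2as$, which forces $d(z,\xi(s))\geq2s$. So $\xi$ continues the segment geodesically for length $r$. The same holds for $\hat u$, and so the continuation stays in $X_t$.

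Repeating this in both directions gives a complete geodesic in $X_t$ along which $u$ increases at rate $a$. The union of all such geodesics is closed. The same distance estimate shows that they cross neither each other nor themselves, so they form a lamination.
\end{proof}

\begin{lemma}\label{Lem:monotone}
The function $M$ is not strictly monotone on any open subinterval of $\mathcal I$.
\end{lemma}

\begin{proof}
Exchanging $u$ and $\hat u$ if necessary, suppose that $M$ is strictly increasing on an open interval $\mathcal J$. Let $\mathcal N\subset X$ be the set where $u$ or $\hat u$ is not differentiable, or where $dw=0$. By Rademacher's theorem and the coarea formula,
\begin{equation}\label{Eq:coarea}
\int_\RR\mathcal H^1(X_t\cap\mathcal N)\,dt=\int_{\mathcal N}|dw|=0,
\end{equation}
where $\mathcal H^1$ is one-dimensional Hausdorff measure.

Let $t\in\mathcal J$ be a point where $M$ has a finite derivative, and put $a=M(t)>0$. There is a number $D$ with $M(t+y)\leq a+Dy$ for small $y\geq0$. Choose $x\in X_t$ with $\Lip_u(x)=a$, and let $\xi$ be a descending path from $x$, as in Lemma~\ref{Lem:curves}. Set $y(s)=w(\xi(s))-t$.

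We have $\Lip_u\geq a$ along $\xi$, and so $M(t+y(s))\geq a$. Strict monotonicity gives $y(s)\geq0$ for small $s$. On the other hand, for almost every small $s$,
\[
y'(s)=(u\circ\xi)'(s)-(\hat u\circ\xi)'(s)\leq-a+M(t+y(s))\leq Dy(s).
\]
Since $y(0)=0$, Gronwall's inequality shows that an initial arc of $\xi$ lies in $X_t$.

On this arc, $u$ and $\hat u$ both decrease at rate at least $a$, while $\Lip_u$ and $\Lip_{\hat u}$ are at most $a$. So for almost every $s$, if both maps are differentiable at $\xi(s)$, then both gradients equal $-a\xi'(s)$. Thus $\mathcal H^1$-almost all of the arc lies in $\mathcal N$, and $\mathcal H^1(X_t\cap\mathcal N)>0$. A monotone function has a finite derivative almost everywhere, so this contradicts \eqref{Eq:coarea}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:converge}]
In the zero class every $u_p$ is constant, so assume $c\neq0$. If $u_p$ does not converge, it has two distinct subsequential limits $u$ and $\hat u$. They agree at $o$, so their difference is not constant. By Lemma~\ref{Lem:maxima}, there is an open interval on which $M$ has no local maximum. On this interval, upper semicontinuity gives
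\[
M(t_2)<\max\{M(t_1),M(t_3)\}\qquad\text{whenever }t_1<t_2<t_3 .
\]
If $M(t_1)\leq M(t_2)$ for some $t_1<t_2$, then $M$ is strictly increasing to the right of $t_2$. Otherwise $M$ is strictly decreasing. Both cases contradict Lemma~\ref{Lem:monotone}.
\end{proof}

\end{document}
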